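\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Gaussian maximizers in Schatten classes and sharp Berger--Coburn estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract}: We prove a noncommutative version of Lieb's theorem on Gaussian kernels. For $p\le 2\le q$, the $p\to q$ norm of a Gaussian operator acting between Lebesgue spaces or Schatten classes can be computed on Gaussians, and it is multiplicative under tensor products. For these exponents, metaplectic operators therefore give the best constants in the Berger--Coburn estimates for Toeplitz operators with arbitrary admissible symbols. This covers every valid estimate between a Schatten norm of the operator and a Lebesgue norm of its Weyl symbol. We also obtain the sharp Hausdorff--Young inequality on the Heisenberg group for all exponents, and the Gaussian minimal output entropy property for all bosonic Gaussian channels.

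\tableofcontents

\section{Introduction and statement of results}

Berger and Coburn \cite{BC} proved that a Toeplitz operator on the Bargmann space is bounded if the heat transform of its symbol is bounded at some time $t<1/4$, and that a bounded operator has bounded heat transforms for $t>1/4$. They conjectured that boundedness is decided at $t=1/4$, where the heat transform is the Weyl symbol. Coburn, Hitrik and Sj\"ostrand \cite{CHS19,CHS24} confirmed this for metaplectic Toeplitz operators, whose symbols are exponentials of complex quadratic forms; see also \cite{CHSW,Xi}. For general symbols both implications are false, by work of Looi \cite{Lo} and Virtanen \cite{Vi}, and the Schatten class version proposed in \cite{BCI} holds only for Hilbert--Schmidt operators \cite{Vi}. It remains to find the exact inequalities that do relate the operator to the heat flow, and to understand what the metaplectic case says about arbitrary symbols. We show here that the metaplectic case decides these inequalities completely when the two exponents lie on opposite sides of $2$.

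\medskip\noindent
We use the model weight $\Phi_0(z)=|z|^2/4$ on $\C^n$. Let $\Pi$ be the orthogonal projection of $L^2(\C^n,e^{-2\Phi_0}L(dz))$ onto the Bargmann space $H_{\Phi_0}$ of its holomorphic elements, and let $k_w$ be the normalized reproducing kernels. A symbol $g$ is {\it admissible} if $gk_w\in L^2(\C^n,e^{-2\Phi_0}L(dz))$ for all $w$. The operator $\Top(g)=\Pi\circ g$ is then densely defined on $H_{\Phi_0}$, and the heat transforms $g^{(t)}=e^{t\Delta}g$ converge absolutely for $0<t\le 1/2$. Lebesgue norms on $\C^n$ will refer to $d\mu=(2\pi)^{-n}L(dz)$. We write $S_q$ for the Schatten class, $S_\infty$ being the space of bounded operators, and $p'$ for the exponent conjugate to $p$. Put
\begin{equation}\label{const}
C_{p,q}(t)=(2p)^{1/p}\,\sup_{\kappa>0}\,\frac{\kappa^{1/p'}}{\big((\kappa+c+1)^q-|\kappa+c-1|^q\big)^{1/q}},\qquad c=|1-4t|,
\end{equation}
where the denominator means $\kappa+c+1$ if $q=\infty$.

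\begin{theo}\label{thBC}
Let $1\le p\le 2\le q\le\infty$, and assume that $q\ge p'$ if $t=1/4$. Every admissible symbol $g$ satisfies
\begin{align}
\|\Top(g)\|_{S_q}&\le C_{p,q}(t)^n\,\|g^{(t)}\|_{L^p}, &&0<t\le 1/4,\label{BC1}\\
\|g^{(t)}\|_{L^{p'}}&\le C_{p,q}(t)^n\,\|\Top(g)\|_{S_{q'}}, &&1/4\le t\le 1/2,\label{BC2}
\end{align}
whenever the right hand side is finite. The constants are best possible, even for Schwartz symbols.
\end{theo}

\noindent
{\it Remark}. The supremum in \eqref{const} comes from the radial metaplectic operators $\lambda^N$, $-1<\lambda<1$, where $N$ is the number operator. For $\lambda>0$ these are multiples of Toeplitz operators from \cite[Section 4]{CHS24}. At $t=1/4$ the estimates fail, with any constant, for all other pairs of exponents; see Section \ref{secBC}. Apart from elementary cases, the sharp constants known to us were those for $t=1/4$, $q=\infty$ \cite{Li2,Vi}, for $t=1/4$ and $q=p'$ an even integer \cite{KR}, and for $t=1/2$ \cite{DP}.

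\bigskip\noindent
Theorem \ref{thBC} is a case of a general principle, which is our main result. By a {\it scale} over $\R^d$ we mean a family $\cE^p$, $1\le p\le\infty$, of one of two kinds:
\begin{itemize}
\item[(L)] $\cE^p=L^p(\R^d)$.
\item[(S)] $d=d_1+d_2$, and $\cE^p$ is the space of kernels of the operators $L^2(\R^{d_2})\to L^2(\R^{d_1})$ of class $S_p$, with the Schatten norm.
\end{itemize}
In both cases $\cS\subset\cE^p\subset\cS'$, $\cE^2=L^2(\R^d)$, and the $L^2$ scalar product puts $\cE^p$ and $\cE^{p'}$ in duality. Translations and modulations of $\R^d$ act isometrically on $\cE^p$.

A {\it Gaussian} is a nonzero multiple of $e^{-Q}$, where $Q$ is a complex quadratic form with $\re Q$ positive definite. Let $D=-i\partial$. A continuous operator $G:\cS(\R^d)\to\cS'(\R^e)$ is called a {\it Gaussian operator} if its kernel is nonzero and is annihilated by a space of dimension $e+d$ of complex linear forms in $(x,D_x)$, $x\in\R^{e+d}$. This holds for the kernels $e^{-Q}\delta_V$, with $V$ a linear subspace and $\re Q\ge0$; see \cite{Ho}. Given scales $\cE$ over $\R^d$ and $\cF$ over $\R^e$, we put
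\[
\|G\|_{p\to q}=\sup_{0\ne F\in\cS}\frac{\|GF\|_{\cF^q}}{\|F\|_{\cE^p}}\in(0,\infty].
\]

\begin{theo}\label{thmain}
Let $G$ be a Gaussian operator between two scales, and let $1\le p\le 2\le q\le\infty$.
\begin{itemize}
\item[\rm(i)] The supremum defining $\|G\|_{p\to q}$ is unchanged if $F$ is restricted to Gaussians.
\item[\rm(ii)] If the kernel of $G$ is a Gaussian, $p>1$ and $q<\infty$, then the norm of $G:\cE^p\to\cF^q$ is attained. The maximizer is a Gaussian, and it is unique up to a scalar factor.
\item[\rm(iii)] If $G_1,G_2$ are Gaussian operators whose source scales are of the same kind, and whose target scales are of the same kind, then
\[
\|G_1\otimes G_2\|_{p\to q}=\|G_1\|_{p\to q}\,\|G_2\|_{p\to q}.
\]
\end{itemize}
\end{theo}

\noindent
{\it Remark}. For two scales of kind (L) this is contained in the work of Lieb \cite{Li1}, from which we take the idea of rotating a product of two maximizers. Lieb's proof starts from multiplicativity, which follows from Minkowski's inequality. For general maps into Schatten classes multiplicativity is false \cite{HW}, and here it comes last. We use only the second variation at a maximizer. The idea that second order optimality can survive a tensor product is due to Gour and Friedland \cite{GF} and Gour and Kemp \cite{GK}, who treated finite dimensional maps with Hilbert space source. Our averaging over phases and use of divided differences have their origin there. The new points are a measure of non-Gaussianity that increases under the duality map (Proposition \ref{propdual}), and the proof that it strictly decreases under $G$ at a non-Gaussian maximizer. The latter uses the strict positivity of the complex canonical relation of $G$, the property that characterizes compactness in \cite{CHS24}.

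\bigskip\noindent
We give two further consequences. Let $\rho(y,\eta)=e^{i(\eta\cdot x-y\cdot D)}$ on $L^2(\R^n)$, and let $\rho(f)=\int f\rho\,d\mu$ be the Weyl transform. The Heisenberg group $\mathbf H^n=\R^{2n}\times\R$, with Haar measure $d\mu\,d\tau$, has the representations
\[
\pi_\lambda(y,\eta,\tau)=e^{2\pi i\lambda\tau}\rho\big(|\lambda|^{1/2}y,\ \operatorname{sgn}(\lambda)|\lambda|^{1/2}\eta\big),\qquad\lambda\ne0,
\]
and Plancherel measure $|\lambda|^nd\lambda$. Let $B_p=(p^{1/p}/p'^{\,1/p'})^{1/2}$ be Beckner's constant \cite{Be}.

\begin{cor}\label{corHY}
For $1<p\le2$ we have, with best possible constants,
\[
\|\rho(f)\|_{S_{p'}}\le B_p^{2n}\|f\|_{L^p},\qquad
\Big(\int\|\pi_\lambda(F)\|_{S_{p'}}^{p'}|\lambda|^nd\lambda\Big)^{1/p'}\le B_p^{2n+1}\|F\|_{L^p(\mathbf H^n)}.
\]
\end{cor}

\noindent
Klein and Russo \cite{KR} proved this in 1978 when $p'$ is an even integer. To our knowledge the other exponents have remained open; see \cite{CMMP} for the problem and for partial results.

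\medskip\noindent
Up to displacements, a bosonic Gaussian channel has the form $\mathcal N(T)=\tr_2(VTV^*)$. Here $V\psi=M(\psi\otimes\psi_0)$, with $M$ a unitary metaplectic operator and $\psi_0$ a normalized Gaussian, and $\tr_2$ is the partial trace over some of the variables. For a density operator $T$, let $H_a(T)=(1-a)^{-1}\log\tr T^a$ if $a>1$, and let $H_1(T)=-\tr T\log T$.

\begin{cor}\label{corch}
For every bosonic Gaussian channel and every $a\ge1$, the infimum of $H_a(\mathcal N(T))$ over all density operators equals the infimum over pure Gaussian states. It is additive under tensor products of Gaussian channels.
\end{cor}

\noindent
For gauge covariant and contravariant channels this is due to Giovannetti, Holevo and Garc\'\i a-Patr\'on \cite{GHG}. The general problem is surveyed in \cite{Hol}.

\medskip\noindent
Section \ref{secdual} concerns the duality map of a single scale. Theorem \ref{thmain} is proved in Section \ref{secmain}, and Theorem \ref{thBC} and the corollaries in Section \ref{secBC}. In Section \ref{secex} we show by an example that Gaussians do not determine the norm when $p=q=\infty$, the exponents of the original conjecture. We do not know the largest range in which Theorem \ref{thmain} holds.

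\section{The duality map and rotations}\label{secdual}

Fix a scale $\cE$ over $\R^d$ and $1<p\le2$, and put $\theta=p-1\in(0,1]$. For $\ell=(\ell',\ell'')\in\C^{2d}$ we write $Z_\ell=\ell'\cdot x+\ell''\cdot D$.

If $\|F\|_p=1$, there is a unique $F^\vee$ in the unit ball of $\cE^{p'}$ with $\ip{F}{F^\vee}=1$. In case (L) it is $F|F|^{\theta-1}$, and in case (S) it is obtained by raising the singular values of $F$ to the power $\theta$. We call $F$ {\it regular} if $\|F\|_p=1$ and $F^\vee\in\cS$. For regular $F$ and real $\ell$, the function $t\mapsto\re\ip{F}{e^{itZ_\ell}F^\vee}$ has a maximum at $t=0$. Hence
\begin{equation}\label{real}
\ip{Z_\ell F}{F^\vee}\in\R,\qquad\ell\in\R^{2d}.
\end{equation}

To treat the two kinds of scale together, we attach to a regular $F$ a measure space $I$ with an involution, two functions $s,s'$ on $I$, and a contraction $X\mapsto\hat X$ from $L^2(\R^d)$ to $L^2(I)$.
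\begin{itemize}
\item[(L)] $I$ is the open set $\{F\ne0\}$ with Lebesgue measure, the involution is the identity, $s=s'=|F|$, and $\hat X=X\overline F/|F|$.
\item[(S)] Write $F=\sum s_j\ip{\cdot}{f_j}e_j$ with $s_j>0$ and $(e_j)$, $(f_j)$ orthonormal. Complete both systems to orthonormal bases, and pad them with zero vectors if needed, so that they have the same index set. Put $s_j=0$ for all new indices. Then $I=\{(j,k);\ s_j+s_k>0\}$ with counting measure, the involution exchanges $j$ and $k$, $s=s_j$, $s'=s_k$, and $\hat X(j,k)=\ip{Xf_k}{e_j}$.
\end{itemize}
Let $X^\star$ be the complex conjugate of $\hat X$ composed with the involution, and put $X^\pm=(\hat X\pm X^\star)/2$. We introduce the weights
\[
\alpha=\frac{s^\theta-s'^{\,\theta}}{s-s'},\qquad\beta=\frac{s^\theta+s'^{\,\theta}}{s+s'},
\]
with $\alpha=\theta s^{\theta-1}$ if $s=s'$. They are invariant under the involution. Since $s,s'$ are bounded, and $\theta\tanh\omega\le\tanh\theta\omega\le\tanh\omega$ for $\omega\ge0$, we have
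\begin{equation}\label{ab}
\inf_I\beta>0,\qquad\theta\beta\le\alpha\le\beta .
\end{equation}

Let $\cT_F$ be the space of $X\in L^2(\R^d)$ with $\|\hat X\|_{L^2(I)}=\|X\|_{L^2}$ and $\int_I\beta|\hat X|^2<\infty$. The first condition says that $X$ vanishes almost everywhere off $I$ in case (L), and that its matrix entries vanish off $I$ in case (S). We call $X\in\cT_F$ {\it elementary} if $\hat X$ is bounded with compact support in $I$. In case (S) this means finite support. On $\cT_F$ we define
\begin{gather*}
u(X,Y)=\int_I\frac{\alpha+\beta}2\,\hat X\,\overline{\hat Y},\qquad
v(X,Y)=\int_I\frac{\alpha-\beta}2\,\hat X\,\overline{Y^\star},\\
h(X)=\int_I\big(\alpha|X^+|^2+\beta|X^-|^2\big)=u(X,X)+\re v(X,X).
\end{gather*}
The form $u$ is Hermitian and positive definite, and $v$ is symmetric and complex bilinear. In particular,
\begin{equation}\label{avg}
h(X)+h(iX)=2u(X,X).
\end{equation}
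Replacing $\alpha,\beta$ by $\alpha^{-1},\beta^{-1}$ gives forms $u^\vee,v^\vee,h^\vee$. By \eqref{ab} these are continuous on all of $L^2(\R^d)$. We add a subscript to indicate $F$ when necessary.

\begin{lemma}\label{taylor}
If $X$ is elementary, then, as $t\to0$ in $\R$,
\[
\frac1p\|F+tX\|_p^p=\frac1p+t\re\ip{X}{F^\vee}+\frac{t^2}2h(X)+o(t^2).
\]
\end{lemma}

\begin{proof}
In case (L) this is Taylor's formula, since $|F|$ is bounded below on the support of $X$. In case (S) only a finite diagonal block $\Sigma$ of $\operatorname{diag}(s_j)$ is perturbed. Its contribution is $\frac12\tr\psi(M+tM')$, where
\[
\psi(\lambda)=\frac{|\lambda|^p}p,\qquad M=\begin{pmatrix}0&\Sigma\\\Sigma&0\end{pmatrix},\qquad M'=\begin{pmatrix}0&\hat X\\X^\star&0\end{pmatrix}.
\]
The compression of $M'$ to $\ker M$ vanishes. The eigenvalues issuing from $0$ are therefore $O(t^2)$, and they contribute $O(|t|^{2p})=o(t^2)$. So we may replace $\psi$ by a smooth function that vanishes near $0$ and agrees with $\psi$ near the other eigenvalues of $M$. The first derivative of the trace at $t=0$ is then $\tr\psi'(M)M'$, and by the Daleckii--Krein formula \cite[Section V.3]{Bh} the second is
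\[
\sum_{a,b}\frac{\psi'(\lambda_a)-\psi'(\lambda_b)}{\lambda_a-\lambda_b}\,|M'_{ab}|^2,
\]
in an eigenbasis of $M$. Take the basis $(\delta_j,\pm\delta_j)/\sqrt2$, with eigenvalues $\pm s_j$. For equal signs the entry of $M'$ is $\pm X^+(j,k)$ and the divided difference is $\alpha$. For opposite signs they are $\pm X^-(j,k)$ and $\beta$.
\end{proof}

If $F_1,F_2$ are regular, then $F_1\otimes F_2$ is regular in the scale of the same kind over $\R^d_x\times\R^d_y$, with dual element $F_1^\vee\otimes F_2^\vee$. In case (S) we use the product bases for it. The simultaneous rotations of the planes $(x_\nu,y_\nu)$ are generated by
\[
J=\sum_{\nu=1}^d(x_\nu D_{y_\nu}-y_\nu D_{x_\nu}).
\]

\begin{lemma}\label{tangent}
Let $F$ be regular. Let $Z=Z_\ell$ with $\ell$ real, or let $F=F_1\otimes F_2$ and $Z=J$. Then $ZF\in\cT_F$, and
\begin{equation}\label{pm}
(ZF^\vee)^+=\beta\,(ZF)^+,\qquad(ZF^\vee)^-=\alpha\,(ZF)^-.
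\end{equation}
\end{lemma}

\begin{proof}
In case (L) we have $Z=a(x)+b(x)\cdot D$ with real coefficients. The function $F=F^\vee|F^\vee|^{1/\theta-1}$ is of class $C^1$, so $ZF$ vanishes almost everywhere off $I$. Writing locally $F=se^{i\phi}$ on $I$, we get
\[
\widehat{ZF}=(a+b\cdot\nabla\phi)s-ib\cdot\nabla s .
\]
The same formula holds for $F^\vee$ with $s^\theta$ in place of $s$, and \eqref{pm} follows.

In case (S), $Z$ acts on kernels by $ZF=aF+Fb$, where $a$ and $b$ are formally self-adjoint differential operators with polynomial coefficients. Both terms are Hilbert--Schmidt, because $F=F^\vee|F|^{1-\theta}=|F^*|^{1-\theta}F^\vee$ and $F^\vee\in\cS$. If $s_j>0$, then $e_j=s_j^{-\theta}F^\vee f_j$ belongs to $\cS$, and likewise $f_j\in\cS$. For $(j,k)\in I$ we can thus define $a_{jk}=\ip{ae_k}{e_j}$ and $b_{jk}=\ip{bf_k}{f_j}$, letting the operator act on a vector that lies in $\cS$. These arrays are Hermitian. The entries of $ZF$ are $a_{jk}s_k+s_jb_{jk}$ on $I$ and vanish off $I$. Consequently,
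\[
(ZF)^\pm(j,k)=\tfrac12(a_{jk}\pm b_{jk})(s_k\pm s_j).
\]
Replacing $s_j$ by $s_j^\theta$ gives the formula for $F^\vee$, and hence \eqref{pm}.

In both cases, \eqref{ab} and \eqref{pm} yield $\int\beta|\widehat{ZF}|^2\le C\|ZF^\vee\|_{L^2}^2<\infty$.
\end{proof}

It follows that
\[
V_F=\{Z_\ell F;\ \ell\in\C^{2d}\}
\]
is a finite dimensional subspace of $\cT_F$. Moreover, for all $\ell\in\C^{2d}$,
\begin{align}
u(X,Z_{\bar\ell}F)-v(X,Z_\ell F)&=\ip{X}{Z_{\bar\ell}F^\vee},&&X\in\cT_F,\label{id1}\\
u^\vee(X,Z_{\bar\ell}F^\vee)-v^\vee(X,Z_\ell F^\vee)&=\ip{X}{Z_{\bar\ell}F},&&X\in L^2.\label{id2}
\end{align}
Indeed, for real $\ell$ these identities restate \eqref{pm}, and all their terms are complex linear in $\ell$.

For regular $F_1,F_2$, with forms $u_1,u_2$, let us put
\[
\Xi=J(F_1\otimes F_2)\in V_{F_1}\otimes V_{F_2},\qquad\Xi'=J(F_1^\vee\otimes F_2^\vee),
\]
and define the finite quantities
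\[
\cP(F_1,F_2)=(u_1\otimes u_2)(\Xi,\Xi),\qquad\cP^\vee(F_1,F_2)=(u_1^\vee\otimes u_2^\vee)(\Xi',\Xi').
\]
They measure the failure of rotation invariance. The next inequality is where the condition $p\le2$ is essential.

\begin{prop}\label{propdual}
We have $\cP(F_1,F_2)\le\cP^\vee(F_1,F_2)$.
\end{prop}

\begin{proof}
Let $I_{12}\subset I_1\times I_2$ and $\alpha_{12},\beta_{12}$ be the space and weights attached to $F_1\otimes F_2$. We claim that
\begin{equation}\label{key}
\alpha_{12}^2\ge\alpha_1\beta_1\alpha_2\beta_2\quad\text{on }I_{12}.
\end{equation}
With $\varphi(a,b)=(a^\theta-b^\theta)/(a-b)$ we have $\alpha=\varphi(s,s')$ and $\alpha\beta=\varphi(s^2,s'^2)$. So the claim reads
\[
\varphi(ac,bd)^2\ge\varphi(a^2,b^2)\,\varphi(c^2,d^2),\qquad a,b,c,d\ge0,\quad ac+bd>0.
\]
By continuity we may take $a,b,c,d>0$. It then suffices that $\log\varphi(e^\sigma,e^\tau)$ be concave in $(\sigma,\tau)$. This holds because
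\[
\varphi(e^{x+\omega},e^{x-\omega})=e^{(\theta-1)x}\,\frac{\sinh\theta\omega}{\sinh\omega},\qquad
\frac{d^2}{d\omega^2}\log\frac{\sinh\theta\omega}{\sinh\omega}=\frac1{\sinh^2\omega}-\frac{\theta^2}{\sinh^2\theta\omega}\le0 .
\]

Put $w=(\alpha_1+\beta_1)(\alpha_2+\beta_2)/4$. By Lemma \ref{tangent}, $\Xi$ vanishes off $I_{12}$. All the weights are invariant under the involution, so \eqref{pm}, \eqref{key} and $\beta_{12}\ge\alpha_{12}$ give
\[
\cP^\vee\ge\int_{I_{12}}w\,\frac{\beta_{12}^2|\Xi^+|^2+\alpha_{12}^2|\Xi^-|^2}{\alpha_1\beta_1\alpha_2\beta_2}\ge\int_{I_{12}}w\big(|\Xi^+|^2+|\Xi^-|^2\big)=\cP .\qedhere
\]
\end{proof}

\begin{lemma}\label{gauss}
If $0\ne F\in L^2(\R^d)$ satisfies $DF=(Mx)F$ for a complex matrix $M$, then $M$ is symmetric and $F$ is a Gaussian. If $F_1,F_2$ are regular and $J(F_1\otimes F_2)=0$, then they are proportional Gaussians.
\end{lemma}

\begin{proof}
The commutators of the operators $D_\nu-(Mx)_\nu$ are constants annihilating $F$, so $M$ is symmetric. Hence $F$ is a multiple of $e^{iMx\cdot x/2}$, and $\operatorname{Im}M>0$ since $F\in L^2$.

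In the second statement the assumption is
\[
\sum_\nu x_\nu F_1\otimes D_\nu F_2=\sum_\nu D_\nu F_1\otimes x_\nu F_2 .
\]
The functions $x_\nu F_1$ are linearly independent, and so are the $x_\nu F_2$. Applying functionals dual to the $x_\nu F_1$ in the first factor, we get $DF_2=(Mx)F_2$ for some $M$, which must be symmetric. Substituting this back gives $DF_1=(Mx)F_1$.
\end{proof}

\section{From maximizers to Gaussians: Proof of Theorem \ref{thmain}}\label{secmain}

We begin with (ii). Let the kernel $K$ of $G$ be a multiple of $e^{-Q}$, with $\re Q>0$. Put $r=q'$, so that $p,r\in(1,2]$, and normalize $G$ by $\|G\|_{p\to q}=1$.

The operator $G$ maps $\cS'$ continuously to $\cS$. It is therefore compact from the reflexive space $\cE^p$ to $\cF^q$, and its norm is attained. Each normalized maximizer $A$ belongs to a {\it maximizing pair} $(A,B)$, by which we mean that
\[
\|A\|_{\cE^p}=\|B\|_{\cF^r}=\ip{GA}{B}=1 .
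\]
The uniqueness of dual elements gives
\begin{equation}\label{EL}
GA=B^\vee,\qquad G^*B=A^\vee .
\end{equation}
Thus $A$ and $B$ are regular, and Section \ref{secdual} applies to them, with the exponents $p$ and $r$. Note that $(B,A)$ is a maximizing pair for $G^*:\cF^r\to\cE^{p'}$, which satisfies the same assumptions as $G$.

We write the canonical relation of $G$ as
\[
\cL=\{(\ell,m)\in\C^{2d}\times\C^{2e};\ GZ_\ell=Z_mG\}.
\]
Up to changes of sign in the coordinates, this is the space of linear forms annihilating $K$, namely the forms $c\cdot(D-iQ''x)$, $c\in\C^{e+d}$. Such a form is real only if $c$ is real and $(\re Q'')c=0$, that is, only if $c=0$. Hence $\cL\cap\overline\cL=0$, and
\begin{equation}\label{span}
\cL+\overline\cL=\C^{2d}\times\C^{2e}.
\end{equation}

\begin{prop}\label{strict}
Let $(A,B)$ be a maximizing pair. Then
\[
u_B^\vee(GX,GX)<u_A(X,X),\qquad0\ne X\in V_A .
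\]
\end{prop}

\begin{proof}
By \eqref{EL}, the linear functional
\[
(\ell,m)\mapsto\ip{Z_\ell A}{A^\vee}-\ip{Z_mB^\vee}{B}
\]
vanishes on $\cL$. By \eqref{real} it is real on real vectors, so it also vanishes on $\overline\cL$. It is therefore zero, and $\ip{X}{A^\vee}=0$ for all $X\in V_A$.

We next compute the second variation. Let $X\in\cT_A$ and $Y\in\cT_B$ be elementary, with $\ip X{A^\vee}=0$. For real $t$ we have
\[
\re\ip{G(A+tX)}{B+tY}\le\frac1q\|A+tX\|_p^q+\frac1r\|B+tY\|_r^r .
\]
By Lemma \ref{taylor} and \eqref{EL}, the two sides agree to first order at $t=0$. The second order terms give
\[
2\re\ip{GX}{Y}-h_B(Y)\le h_A(X).
\]
Put $W=GX$, and choose $\hat Y=1_E(\alpha_B^{-1}W^++\beta_B^{-1}W^-)$, where $E\subset I_B$ is compact and invariant under the involution. This does define an elementary $Y$: in case (S) we have $\alpha_B=\beta_B$ at any entry involving a zero basis vector, so $\hat Y$ vanishes there together with $\hat W$. Letting $E$ exhaust $I_B$, we obtain
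\begin{equation}\label{second}
h_B^\vee(GX)\le h_A(X).
\end{equation}
The elementary vectors are dense in $\cT_A$ for the norm $h_A^{1/2}$, which dominates the $L^2$ norm. Those in the kernel of the continuous functional $\ip{\cdot}{A^\vee}$ are therefore dense in that kernel. So \eqref{second} holds on $V_A$, and \eqref{avg} gives $u_B^\vee(GX,GX)\le u_A(X,X)$.

Suppose that equality holds for some $X\in V_A$. The real quadratic form $h_A-h_B^\vee\circ G$ is non-negative on $V_A$ and vanishes at $X$ and $iX$. Both vectors then lie in its radical. Separating the sesquilinear and bilinear parts, we get
\begin{equation}\label{uv}
u_A(X,X')=u_B^\vee(GX,GX'),\qquad v_A(X,X')=v_B^\vee(GX,GX'),\qquad X'\in V_A.
\end{equation}
Let $(\ell,m)\in\cL$ and $X'=Z_\ell A$, so that $GX'=Z_mB^\vee$. The first identity becomes
\begin{equation}\label{lm}
u_A(X,Z_\ell A)=u_B^\vee(GX,Z_mB^\vee).
\end{equation}
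On the other hand, $Z_{\bar\ell}G^*=G^*Z_{\bar m}$, and hence $\ip{X}{Z_{\bar\ell}A^\vee}=\ip{GX}{Z_{\bar m}B}$. We expand the two sides by \eqref{id1} and \eqref{id2}. The terms containing $v$ cancel by \eqref{uv}, and what remains is \eqref{lm} with $(\bar\ell,\bar m)$ in place of $(\ell,m)$.

By \eqref{span}, the identity \eqref{lm} now holds for all $(\ell,m)$. Taking $m=0$ and $\ell$ such that $Z_\ell A=X$, we find $u_A(X,X)=0$, so $X=0$.
\end{proof}

Let $(A_1,B_1)$ and $(A_2,B_2)$ be two maximizing pairs, possibly equal. The function $K\otimes K$ is invariant under the rotations mixing its two factors, so $(G\otimes G)J=J(G\otimes G)$. Thus
\[
(G\otimes G)\,J(A_1\otimes A_2)=J(B_1^\vee\otimes B_2^\vee).
\]
The spaces $V_{A_1},V_{A_2}$ are finite dimensional. By Proposition \ref{strict}, $G$ has norm less than $1$ on each of them, with respect to the Hermitian forms $u_{A_j}$ and $u_{B_j}^\vee$. The same is then true of $G\otimes G$ on $V_{A_1}\otimes V_{A_2}$. Hence
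\[
\cP^\vee(B_1,B_2)\le\cP(A_1,A_2),
\]
with strict inequality unless $J(A_1\otimes A_2)=0$. The same argument for $G^*$ gives $\cP^\vee(A_1,A_2)\le\cP(B_1,B_2)$. Using Proposition \ref{propdual} twice, we get
\[
\cP(A_1,A_2)\le\cP^\vee(A_1,A_2)\le\cP(B_1,B_2)\le\cP^\vee(B_1,B_2)\le\cP(A_1,A_2).
\]
None of these inequalities can be strict, so $J(A_1\otimes A_2)=0$. By Lemma \ref{gauss}, $A_1$ and $A_2$ are proportional Gaussians. This proves (ii).

\bigskip\noindent
To treat general Gaussian operators and the endpoint exponents, we regularize with $R_\varepsilon=e^{-\varepsilon(x^2+D^2)}$. Mehler's formula can be written
\[
R_\varepsilon=e^{-ax^2}e^{-bD^2}e^{-ax^2},\qquad a=\tfrac12\tanh\varepsilon,\quad b=\tfrac12\sinh2\varepsilon .
\]
Each factor is an average of modulations or translations, so $R_\varepsilon$ is a contraction on every space of every scale. It maps $\cS'$ injectively into $\cS$, and it tends to the identity on $\cS$ as $\varepsilon\to0$. We also have $R_\varepsilon Z_\ell=Z_{T\ell}R_\varepsilon$ for an invertible matrix $T$.

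Let $G$ be any Gaussian operator, with kernel $K$. The kernel of $G_\varepsilon=R_\varepsilon GR_\varepsilon$ is the nonzero Schwartz function $R_\varepsilon K$. It is annihilated by a space of linear forms of dimension $e+d$, and this space contains no nonzero form in $x$ alone. By Lemma \ref{gauss}, $R_\varepsilon K$ is a Gaussian, so (ii) applies to $G_\varepsilon$. For the same reason, $R_\varepsilon$ maps Gaussians to Gaussians.

\begin{prop}\label{approx}
Let $\mathcal G$ be a set of Gaussians that is stable under all $R_\varepsilon$. Assume that it contains the maximizers of $G_\varepsilon:\cE^{\tilde p}\to\cF^{\tilde q}$ for all $\varepsilon>0$ and $1<\tilde p\le2\le\tilde q<\infty$. Then
\[
\|G\|_{p\to q}=\sup_{F\in\mathcal G}\frac{\|GF\|_q}{\|F\|_p},\qquad1\le p\le2\le q\le\infty .
\]
\end{prop}

\begin{proof}
Let $C$ be the right hand side, which we may assume finite, and let $r=q'$. Take $\tilde p=p$ if $p>1$, and let $\tilde p\downarrow1$ if $p=1$. Choose $\tilde r=\tilde q\,'$ from $r$ in the same way. For a maximizing pair $(A,B)$ of $G_\varepsilon$ with these exponents,
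\[
\|G_\varepsilon\|_{\tilde p\to\tilde q}=\ip{GR_\varepsilon A}{R_\varepsilon B}\le C\|R_\varepsilon A\|_p\|R_\varepsilon B\|_r\le C\|R_\varepsilon\|_{\tilde p\to p}\|R_\varepsilon\|_{\tilde r\to r}.
\]
Interpolation between $\|R_\varepsilon\|_{1\to1}\le1$ and $\|R_\varepsilon\|_{2\to1}<\infty$ shows that $\limsup_{\tilde p\downarrow1}\|R_\varepsilon\|_{\tilde p\to1}\le1$. The norms of a Schwartz function depend continuously on the exponent. In all cases we therefore have
\[
|\ip{GR_\varepsilon F}{R_\varepsilon H}|\le C\|F\|_p\|H\|_r,\qquad F,H\in\cS .
\]
Letting $\varepsilon\to0$ and using duality, we get $\|GF\|_q\le C\|F\|_p$.
\end{proof}

Taking for $\mathcal G$ the set of all Gaussians, we obtain (i).

For (iii), note that the kernel of $(G_1)_\varepsilon$ is even. So $(G_1\otimes G_2)_\varepsilon$ commutes with the change of sign of all the variables of the first factor, and this change of sign is an isometry in both scales. By uniqueness, the exponent of the Gaussian maximizer contains no term mixing the two factors. Proposition \ref{approx} thus applies with $\mathcal G$ the set of tensor products of two Gaussians. On these the quotient of norms factorizes, and (iii) follows from (i). \qed

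\section{Sharp heat flow estimates: Proof of Theorem \ref{thBC} and of the corollaries}\label{secBC}

We identify $H_{\Phi_0}$ with $L^2(\R^n)$ by the Bargmann transform, and $\C^n$ with $\R^{2n}$ by $z=x-i\xi$. We recall from \cite{BC,Fo} that
\begin{equation}\label{facts}
\tr\big(a^w(b^w)^*\big)=\int a\bar b\,d\mu,\qquad\ip{a^wk_z}{k_z}=e^{\Delta/4}a(z),\qquad\ip{\Top(g)k_z}{k_z}=g^{(1/2)}(z).
\end{equation}
For $s\ge0$ put
\[
W_sf=(e^{s\Delta}f)^w .
\]
We regard $W_s$ as an operator from a scale of kind (L) to a scale of kind (S), both over $\R^{2n}$. It maps $f$ to
\[
(2\pi)^{-n}\iint e^{i(x-y)\cdot\xi-s|x-y|^2}\,\big(e^{s\Delta}\delta\big)\Big(\frac{x+y}2-x'\Big)f(x',\xi)\,dx'\,d\xi,
\]
so it is a Gaussian operator. By \eqref{facts}, its adjoint with respect to $\mu$ maps $a^w$ to $e^{s\Delta}a$.

We now identify the maximizers of $(W_s)_\varepsilon$. On operator kernels the regularization acts by $T\mapsto R_\varepsilon TR_\varepsilon$. If $U\in U(n)$, then $W_s(f\circ U)$ is conjugate to $W_sf$ by a unitary operator that commutes with the harmonic oscillator. Moreover, $W_s\bar f=(W_sf)^*$. The set of maximizers of $(W_s)_\varepsilon$ is therefore invariant under $f\mapsto f\circ U$ and $f\mapsto\bar f$. By Theorem \ref{thmain}(ii), each maximizer is a multiple of one of the functions
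\[
\gamma_\kappa(z)=(2/\kappa)^ne^{-|z|^2/\kappa},\qquad\kappa>0 .
\]
The nonzero multiples of these functions form a set stable under $R_\varepsilon$, so Proposition \ref{approx} applies to it.

We have $e^{s\Delta}\gamma_\kappa=\gamma_{\kappa+4s}$. With $N=(x^2+D^2-n)/2$, Mehler's formula gives
\begin{equation}\label{mehler}
\gamma_\kappa^w=\Big(\frac2{\kappa+1}\Big)^n\Big(\frac{\kappa-1}{\kappa+1}\Big)^N .
\end{equation}
Hence
\begin{equation}\label{norms}
\|\gamma_\kappa\|_{L^p}^{1/n}=p^{-1/p}(2/\kappa)^{1/p'},\qquad
\|\gamma_\kappa^w\|_{S_q}^{1/n}=\frac2{\big((\kappa+1)^q-|\kappa-1|^q\big)^{1/q}},
\end{equation}
and we conclude that
\begin{equation}\label{Wnorm}
\|W_s\|_{L^p\to S_q}=C_{p,q}(t)^n,\qquad s=|t-1/4|,\quad1\le p\le2\le q\le\infty .
\end{equation}
This is finite unless $s=0$ and $q<p'$.

\medskip\noindent
It remains to pass to admissible symbols. Let $t\le1/4$ and $g^{(t)}\in L^p$, and put $T=W_sg^{(t)}\in S_q$. By \eqref{facts} and Fubini's theorem,
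\[
\ip{Tk_z}{k_z}=e^{(1/2-t)\Delta}g^{(t)}(z)=\ip{gk_z}{k_z}.
\]
Apart from normalizing factors, $\ip{Tk_w}{k_z}$ and $\ip{gk_w}{k_z}$ are holomorphic in $(z,\bar w)$. They agree on the diagonal, and hence everywhere. It follows that $T^*k_z=\Pi(\bar gk_z)$, so that $\ip{T\psi}{k_z}=\ip{g\psi}{k_z}$ for all $\psi$ in the domain of $\Top(g)$. Thus $T$ extends $\Top(g)$, and \eqref{Wnorm} gives \eqref{BC1}.

Now let $t\ge1/4$ and $\Top(g)\in S_{q'}\subset S_2$, with Weyl symbol $a\in L^2$. By \eqref{facts} we have $e^{\Delta/4}(a-g^{(1/4)})=0$, and the integral converges absolutely at every point. The uniqueness theorem for the two-sided Laplace transform gives $a=g^{(1/4)}$. Hence $g^{(t)}=W_s^*\Top(g)$, and \eqref{BC2} follows from \eqref{Wnorm} by duality.

For each $t$, the functions $g^{(t)}$ with $g\in\cS$ include all Schwartz functions with compactly supported Fourier transform. They are thus dense in $\cS$. Consequently they are dense in $L^p$, and the operators $\Top(g)=(g^{(1/4)})^w$ are dense in $S_{q'}$. So neither constant can be lowered, and Theorem \ref{thBC} is proved. \qed

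\medskip\noindent
{\it Remark}. Suppose that $W_0:L^p\to S_q$ is bounded for some $p,q\in[1,\infty]$. Letting $\kappa\to0$ and $\kappa\to\infty$ in \eqref{norms} shows that $q\ge\max(p,p')$. We must also have $p\le2$, since for $p'<2$ the Weyl symbols of rank one operators of norm one are not bounded in $L^{p'}$; see \cite{Vi}. This explains why no other exponents are possible at $t=1/4$.

\begin{proof}[Proof of Corollary \ref{corHY}]
Let $q=p'\ge2$. The convexity of $y^{q-1}$ gives $(\kappa+1)^q-|\kappa-1|^q\ge2q\kappa$ for all $\kappa>0$, and the ratio of the two sides tends to $1$ as $\kappa\to0$. Thus $C_{p,p'}(1/4)=2^{2/p-1}B_p^2$.

Let $P$ be the parity operator. Then $a^w=2^n\int a(z)\rho(2z)P\,d\mu(z)$, that is, $a^wP=\rho(f)$ with $f(z)=2^{-n}a(z/2)$. Since $\|f\|_p=2^{n(2/p-1)}\|a\|_p$, the first inequality follows from \eqref{Wnorm}. Its constant is approached by $f=\gamma_\kappa$ as $\kappa\to0$.

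We pass to $\mathbf H^n$ as in \cite{KR}. Put $F^\lambda(z)=\int F(z,\tau)e^{2\pi i\lambda\tau}d\tau$. After scaling, the first inequality reads
\[
|\lambda|^{n/p'}\|\pi_\lambda(F)\|_{S_{p'}}\le B_p^{2n}\|F^\lambda\|_{L^p}.
\]
By Minkowski's inequality and Beckner's inequality on $\R$, the $L^{p'}(d\lambda)$ norm of $\|F^\lambda\|_{L^p}$ is at most $B_p\|F\|_{L^p}$. For $F=\gamma_1(z)e^{-\varepsilon\tau^2}$ these two steps are equalities. As $\varepsilon\to0$, $F^\lambda$ concentrates at $\lambda=0$, where the ratio of the two sides in the last display tends to $1$. So $B_p^{2n+1}$ is best possible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corch}]
Conjugation by $M$ preserves linear forms in $(x,D)$, so $V$ is a Gaussian operator. We view $V\psi$ as an operator kernel whose second group of variables is the one traced out. The output of the pure state $\psi$ is then $(V\psi)(V\psi)^*$. By convexity of the norm,
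\[
\sup_T\|\mathcal N(T)\|_{S_a}=\|V\|_{L^2\to S_{2a}}^2,
\]
where $T$ ranges over density operators. For $a>1$ the assertions thus follow from Theorem \ref{thmain}(i) and (iii).

Let $m_a$ and $m_a^G$ be the infima of the output entropy over all states and over pure Gaussian states. For $1<a\le2$ we have $m_a^G=m_a\le m_1\le m_1^G$. The spectrum of a Gaussian output state is a product of a fixed number of geometric distributions. In computing $m_a^G$ we may restrict attention to outputs with $H_2\le m_1^G+1$. The ratios of their geometric distributions lie in a compact subset of $[0,1)$, where $H_a\to H_1$ uniformly as $a\downarrow1$. Hence $m_1=m_1^G=\lim_{a\downarrow1}m_a$, which proves both assertions for $a=1$.
\end{proof}

\section{An explicit example}\label{secex}

The original estimate of Berger and Coburn is \eqref{BC1} with $p=q=\infty$ and $t<1/4$. We show that its best constant is not determined by Gaussians. In particular, the assumption $p\le2\le q$ in Theorem \ref{thmain} cannot be weakened to $p\le q$.

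\begin{prop}
Let $n=1$. Every Gaussian $f$ satisfies $\|W_{1/8}f\|_{S_\infty}\le\|f\|_{L^\infty}$, but there is $g\in\cS$ such that $\|\Top(g)\|_{S_\infty}>\|g^{(1/8)}\|_{L^\infty}$.
\end{prop}

\begin{proof}
For unit vectors $\psi,\chi$, let $a$ be the Weyl symbol of $\ip{\cdot}{\chi}\psi$, and put $b=e^{\Delta/8}a$. Then
\begin{equation}\label{pair}
\ip{(W_{1/8}f)\psi}{\chi}=\int fb\,d\mu .
\end{equation}
First let $\psi=\chi$ with $N\psi=\psi$. Then $b$ is real, $\int b\,d\mu=1$, and $b(0)=\ip{\gamma_{1/2}^w\psi}{\psi}=-4/9$ by \eqref{mehler}. Thus $\|b\|_{L^1}>1$. The functions $g^{(1/8)}$, $g\in\cS$, are dense in $\cS$, so \eqref{pair} gives the second assertion.

If $f$ is a Gaussian, so is the kernel of $W_{1/8}f$. By Theorem \ref{thmain}(ii) with $p=q=2$, its norm is attained in \eqref{pair} at Gaussians $\psi,\chi$. It suffices to show that $\|b\|_{L^1}\le1$ for such a pair.

Put $w=z/\sqrt2$, so that $d\mu=L(dw)/\pi$ and $\Delta=2\partial_w\partial_{\bar w}$. In the Bargmann space, $\psi$ and $\chi$ are multiples of $e^{\zeta w^2/2}$ and $e^{\eta w^2/2}$, with $|\zeta|,|\eta|<1$. Let
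\[
m=\zeta\bar\eta,\qquad y=\big((1-|\zeta|^2)(1-|\eta|^2)\big)^{1/2}\le1-|m| .
\]
Up to a constant of modulus one,
\[
e^{(1/4+\tau/2)\Delta}a=\Big(\frac yE\Big)^{1/2}\exp\frac{\zeta w^2+\bar\eta\bar w^2-2(1+\tau-\tau m)|w|^2}{2E},\qquad E=(1+\tau)^2-\tau^2m .
\]
Indeed, this holds at $\tau=0$ by \eqref{facts}, and the coefficients solve the ordinary differential equations imposed by the heat flow.

At $\tau=-1/4$ we get $|b|=4(y/|9-m|)^{1/2}\exp(-c_1|w|^2+\re(c_2w^2))$, where
\[
c_1=\re\frac{4(3+m)}{9-m},\qquad c_2=\frac{8\zeta}{9-m}+\frac{8\eta}{9-\bar m}.
\]
The exponential has integral $(c_1^2-|c_2|^2)^{-1/2}$. Using $|\zeta|^2+|\eta|^2=1+|m|^2-y^2$, we find
\[
\|b\|_{L^1}^2=\frac{y\,|9-m|}{5-2\re m-3|m|^2+4y^2}.
\]
Put $\delta=|m|-\re m\ge0$. Then $|9-m|^2=(9-|m|)^2+18\delta$, so the numerator is at most $y(9-|m|)+2\delta$. The denominator exceeds this bound by
\[
(1-|m|-y)(5+3|m|-4y)\ge0,
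\]
and therefore $\|b\|_{L^1}\le1$.
\end{proof}

\end{document}
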